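\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[numbers]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\iid}{\mathrm{iid}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\argmax}{argmax}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclarePairedDelimiter{\norm}{\|}{\|}
\DeclarePairedDelimiter{\inner}{\langle}{\rangle}

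\begin{document}

\title{On the minimax optimality of convex-constrained\\ least squares estimators under misspecification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider least squares regression over a convex class of functions. When the regression function belongs to the class, least squares can miss the minimax rate by a power of the sample size. We study the misspecified problem, in which the regression function is unrestricted and the target is its projection onto the class. For every convex class, we prove that least squares is minimax optimal for this problem up to a universal power of $\log n$, when risks are maximized over designs. The comparison is with all estimators, and no entropy condition is needed. For bounded classes the same holds in distribution-free regression with random design. Lower bounds for least squares thus become lower bounds for every method. For example, in convex regression in dimension $d\ge5$, misspecification changes the minimax rate from $n^{-4/(d+4)}$ to $n^{-2/d}$, up to logarithms.
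\end{abstract}

\section{Introduction}

Regression at fixed design points $x_1,\dots,x_n$ in a set $\X$ leads to the model
\begin{equation}\label{eq:model}
Y=\theta^*+\sigma Z,
\end{equation}
where $\theta^*\in\R^n$ is unknown, $\sigma>0$, and $Z\sim N(0,I_n)$ unless we say otherwise. A convex class $\F$ of real functions on $\X$ determines the closed convex set
\[
\C=\C_x\coloneqq\operatorname{cl}\{(f(x_1),\dots,f(x_n)):f\in\F\}.
\]
The least squares estimator is the Euclidean projection $\hat\theta(Y)\coloneqq\Pi_\C(Y)$. Isotonic, convex and Lipschitz regression are of this form, as is the constrained lasso.

In the \emph{well-specified} setting $\theta^*\in\C$, the benchmark for $\hat\theta$ is the minimax risk
\[
R(\C)\coloneqq\inf_g\sup_{\theta^*\in\C}\E\norm{g(Y)-\theta^*}^2 .
\]
This risk is governed by local entropy \citep{neykov}, whereas the risk of $\hat\theta$ is governed by local Gaussian widths \citep{chatterjee}. The two can be far apart. Suboptimality of least squares goes back to \citet{birge}, and convex examples were given by \citet{zhang} and \citet{chatterjee}. \citet{kggs} showed that in convex regression in dimension $d\ge5$, the average squared error of least squares is $n^{-2/d}$ up to logarithms, against the minimax rate $n^{-4/(d+4)}$. \citet{wang} removed the logarithms and treated Lipschitz regression. \citet{kpr} proved that any such gap in the model \eqref{eq:model} is due to bias, and they called for methods that remove this bias.

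In the \emph{misspecified} setting $\theta^*$ is arbitrary, and the natural target is its best approximation $\Pi_\C(\theta^*)$. Following \citet{fang}, we measure the accuracy of an estimator $g$ by the \emph{misspecified risk}
\begin{equation}\label{eq:M}
M(g,\theta^*)\coloneqq\E\norm{g(Y)-\Pi_\C(\theta^*)}^2 .
\end{equation}
For $g=\hat\theta$, \citet{bellec} bounded this risk in terms of a tangent cone. \citet{fang} found its low noise limit for polyhedra, extending a result of \citet{oymak}. These results describe least squares, but they do not say whether another estimator would do better.

To ask this precisely, we compare
\[
\LL_n(\F)\coloneqq\sup_x\,\sup_{\theta^*}M(\hat\theta,\theta^*)
\qquad\text{and}\qquad
\MM_n(\F)\coloneqq\sup_x\,\inf_g\,\sup_{\theta^*}M(g,\theta^*).
\]
Here $x$ ranges over designs with at most $n$ points, repetitions allowed. The estimator $g$ may use the design, the value of $\sigma$ and the normality of the noise, and it need not take values in $\C$. The well-specified theory suggests that $\MM_n$ should often be much smaller than $\LL_n$. Our main result, Theorem~\ref{thm:fixed}, is that for \emph{every} convex class and every $n\ge2$,
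\begin{equation}\label{eq:main}
\MM_n(\F)\le\LL_n(\F)\le c\,(\log n)^{28}\,\MM_{2n}(\F),
\end{equation}
where $c$ is an absolute constant. Theorem~\ref{thm:random} is the analogue for bounded classes and i.i.d.\ data from an arbitrary distribution, with the same sample size on both sides.

Inequality \eqref{eq:main} means that the known polynomial improvements over the worst-case rate of least squares depend on the model being correct. An estimator that must track the projection at every $\theta^*$ and every design can gain only logarithmic factors. In particular, the slow rates of convex and Lipschitz least squares are, up to logarithms, the minimax rates of the misspecified problems.

\citet{rst} showed that misspecification can slow down the minimax \emph{excess} risk for certain large classes. For estimators with values in $\C$, the excess risk is an upper bound for \eqref{eq:M}, so lower bounds on it do not answer our question. Our method is closer to the moment matching used for nonsmooth functionals \citep{lepski,cailow,wuyang} and for tolerant testing \citep{canonne,kania}. Those arguments exploit the explicit form of a particular functional. Since $\Pi_\C$ has no explicit form, we match moments at a sequence of scales and change the design from each scale to the next.

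Section~\ref{sec:background} collects notation and facts about projections. The two theorems are stated and proved in Section~\ref{sec:main}. Section~\ref{sec:examples} shows that neither the supremum over designs nor a logarithmic factor can be dropped, and then treats convex and Lipschitz regression. Section~\ref{sec:discussion} gives a geometric formula for the minimax risk. Proofs of the intermediate results are in the appendix.

\section{Background and Notation}\label{sec:background}

We write $a\lesssim b$ if $a\le cb$ for an absolute constant $c$, and we put $\lambda=\lambda_n\coloneqq\lceil\log_2(2n)\rceil$. Convex sets are nonempty, $\Pi\coloneqq\Pi_\C$, and $\eps=(\eps_1,\dots,\eps_n)$ is a vector of independent uniform signs.

For random design we will group observations in pairs. We therefore allow a vector $u=(u_1,\dots,u_n)$ to have entries in $\HH$, where $\HH=\R$ or $\HH=\R^2$, and we write $|u_i|$ for Euclidean length. Only $\HH=\R$ is needed for \eqref{eq:main}. For $w\in\R^n$, the expressions $wu$ and $u/w$ are entrywise. For $w\ge0$ we put
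\[
\inner{u,v}_w\coloneqq\sum_iw_i\inner{u_i,v_i},\qquad \norm u_w^2\coloneqq\inner{u,u}_w .
\]
For $w>0$, the projection onto $\C$ in this norm is $\Pi_w$. A \emph{box} $Q$ is a product of closed intervals, possibly unbounded, one for each real coordinate. Extending each interval by $t$ at both ends gives the box $Q^{+t}$.

Let $w$ have positive integer entries. Observing the $i$th entry $w_i$ times and averaging gives
\begin{equation}\label{eq:weighted}
Y_i=\theta_i+\sigma w_i^{-1/2}Z_i,\qquad i=1,\dots,n,
\end{equation}
with independent standard Gaussian $Z_i\in\HH$. For a box $\Theta$, define
\begin{equation}\label{eq:delta}
\delta_w^2\coloneqq\inf_g\sup_{\theta\in\Theta}\E\norm{g(Y)-\Pi_w(\theta)}_w^2,
\qquad
\delta^2(\C,\sigma,\Theta)\coloneqq\max_{w:\ \sum_iw_i\le2n}\delta_w^2 .
\end{equation}
The individual replicates can be simulated from their averages, by sufficiency. Averaging an estimator over replicates, or over auxiliary randomness, does not increase its risk. So $\delta_w^2$ is at most the minimax misspecified risk of the replicated design. In particular,
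\begin{equation}\label{eq:deltaM}
\delta^2(\C_x,\sigma,\R^n)\le\MM_{2n}(\F).
\end{equation}

We need two consequences of the optimality condition $\inner{y-\Pi(y),z-\Pi(y)}\le0$, $z\in\C$. The first concerns rescaling. For $\kappa\ge1$ let $\theta^{(\kappa)}\coloneqq\Pi(\theta)+(\theta-\Pi(\theta))/\kappa$. Then $\Pi(\theta^{(\kappa)})=\Pi(\theta)$, and for every $z$,
\begin{equation}\label{eq:scaling}
\norm{\Pi(\theta+z)-\Pi(\theta)}\le\kappa\,\norm{\Pi(\theta^{(\kappa)}+z/\kappa)-\Pi(\theta^{(\kappa)})}.
\end{equation}
To see this, translate so that $\Pi(\theta)=0$, and let $p=\Pi((\theta+z)/\kappa)$ and $q=\Pi(\theta+z)$. The two optimality conditions give $\inner{q-\kappa p,q-p}\le0$. By Cauchy--Schwarz, $(\norm q-\kappa\norm p)(\norm q-\norm p)\le0$, which proves \eqref{eq:scaling}.

The second concerns reweighting. Fix $f\in\C$ and let
\begin{equation}\label{eq:u}
u(b,w)\coloneqq\argmax_{u\in\C-f}\bigl\{\inner{b,u}-\tfrac12\norm u_w^2\bigr\}=\Pi_w(f+b/w)-f .
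\end{equation}
Projections are nonexpansive, so
\begin{equation}\label{eq:nonexp}
\norm{u(b,w)-u(b',w)}_w^2\le\sum_i|b_i-b_i'|^2/w_i .
\end{equation}
Now let $h\ge0$, $u=u(b,w)$ and $u'=u(b,w+h)$. Adding the optimality conditions gives
\[
\norm{u'-u}_w^2+\norm{u'}_h^2\le\inner{u,u'}_h\le\norm u_h\norm{u'}_h .
\]
Hence
\begin{equation}\label{eq:reweight}
\norm{u'}_h\le\norm u_h\qquad\text{and}\qquad\norm{u'-u}_w\le\tfrac12\norm u_h .
\end{equation}

\section{Main theorems: least squares is nearly minimax}\label{sec:main}

Our first theorem bounds the risk of least squares on a given convex set by the minimax risk of the same problem with some observations repeated.

\begin{theorem}[Fixed design]\label{thm:fixed}
Let $\C\subseteq\R^n$ be closed and convex, and let $Y=\theta^*+\sigma Z$ with $\theta^*\in\R^n$. Suppose that the law of $Z$ is invariant under changing the sign of any coordinate. Then
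\begin{equation}\label{eq:fixed}
M(\hat\theta,\theta^*)\lesssim\lambda^{27}\,\delta^2(\C,\sigma,\R^n)\;\E\max\{1,\norm Z_\infty^2\}.
\end{equation}
In particular, under Gaussian noise every convex class $\F$ satisfies
\[
\MM_n(\F)\le\LL_n(\F)\lesssim\lambda^{28}\MM_{2n}(\F).
\]
\end{theorem}

The class may be unbounded and may depend on $n$. We have allowed $\theta^*$ to take different values at copies of the same design point, but this does not affect $\MM_n$ or $\LL_n$. Indeed, the projection depends only on the averages over copies, and one can replace the responses at each point by simulated replicates with the same average.

We turn to random design. Let $\F$ be a convex class of measurable functions from $\X$ to $[-1,1]$. We observe $n$ independent pairs $(X_i,Y_i)$ from an arbitrary distribution $P$ on $\X\times[-2,2]$. Write $\norm\cdot_P$ for the $L^2$ norm under the law of $X$, and $f_P$ for the projection of $\E[Y\mid X]$ onto the closure of $\F$. Let $\hat f_n$ be any minimizer of $\sum_{i\le n}(Y_i-f(X_i))^2$ over $\F$. As usual, we assume that minimizers exist and that the losses and suprema below are measurable. Define
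\[
\LL_n^\iid(\F)\coloneqq\sup_P\E\norm{\hat f_n-f_P}_P^2,
\qquad
\MM_n^\iid(\F)\coloneqq\inf_g\sup_P\E\norm{g-f_P}_P^2,
\]
where the infimum is over all estimators based on the $n$ pairs. These risks are averages, while $\LL_n$ and $\MM_n$ are sums.

\begin{theorem}[Random design]\label{thm:random}
For every such class $\F$ and every $n$,
\[
\MM_n^\iid(\F)\le\LL_n^\iid(\F)\lesssim\lambda^{31}\MM_n^\iid(\F).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:fixed}}

Both theorems rest on the following lemma, which is proved in Appendix~\ref{app:key}.

\begin{lemma}[Key lemma]\label{lem:key}
There is a number $\tau=\tau_n\in(0,1)$ with $\tau^{-2}\lesssim\lambda^{16}$ for which the following holds. Let $\C\subseteq\HH^n$ be closed and convex, and let $Q$ be a box containing $\C$. If $\theta\in Q$ and $r\in\HH^n$ has $\max_i|r_i|\le1$, then
\[
\E\norm{\Pi(\theta+\sigma\tau\,\eps r)-\Pi(\theta)}^2\lesssim\lambda^{11}\bigl(\delta^2(\C,\sigma,Q^{+2\sigma})+\sigma^2\bigr).
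\]
\end{lemma}

The idea is to regard the noise $\sigma\tau\,\eps r$ as a random perturbation of the mean. If the projection can be estimated, it must be nearly the same under any two priors that the data cannot distinguish. By matching moments, we exchange the perturbation for a larger one supported on about $K^2$ times fewer entries, where $K$ is a power of $\log n$. We then observe these entries $K^2$ times as often. This multiplies the noise in their response totals by $K$, which leaves room for another exchange. Each round uses the same small share of the $n$ extra observations. After $O(\log n)$ rounds, so few entries are perturbed that their effect is negligible.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
We may write $Z_i=\eps_i|Z_i|$ with $\eps$ independent of the absolute values. Condition on the absolute values, and put $a=\max\{1,\norm Z_\infty\}$ and $r_i=|Z_i|/a$. Apply \eqref{eq:scaling} with $\kappa=a/\tau$, and then Lemma~\ref{lem:key} with $Q=\R^n$. Writing $\delta^2=\delta^2(\C,\sigma,\R^n)$, we obtain
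\[
M(\hat\theta,\theta^*)\lesssim\lambda^{27}(\delta^2+\sigma^2)\,\E a^2 .
\]
The two-point method \citep{tsybakov} on a segment in $\C$ gives $\delta^2\gtrsim\min\{\sigma^2,\diam(\C)^2\}$. This proves \eqref{eq:fixed} if $\diam(\C)\ge\sigma$. Otherwise $M(\hat\theta,\theta^*)\le\diam(\C)^2\lesssim\delta^2$. The last assertion follows from \eqref{eq:deltaM}, since $\E a^2\lesssim\lambda$ for Gaussian noise.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:random}}

Put $\rho^2\coloneqq\MM_n^\iid(\F)+1/n$, and fix an estimator $g$ with values in $[-1,1]$ whose risk is at most $\rho^2$ for every $P$. We use two more lemmas, proved in Appendix~\ref{app:random}. The first turns $g$ into an estimator for the Gaussian model.

\begin{lemma}\label{lem:transfer}
Let $\sigma=1/(8\lambda)$. For every design with $m$ points, where $n\le m\le4n^3$, the minimax misspecified risk over $\theta^*\in[-3/2,3/2]^m$ is $\lesssim m\rho^2$.
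\end{lemma}

The second compares the norm on a sample with the norm on a random half. For a design with $2m$ points and $e\in\{-1,1\}^{2m}$, let
\[
W(e)\coloneqq\sup_{h\in\C-\C}\bigl\{\norm h^2-2\norm h_{1+e}^2\bigr\}
=\sup_{h\in\C-\C}\Bigl\{\sum_{e_i=-1}h_i^2-3\sum_{e_i=1}h_i^2\Bigr\}.
\]

\begin{lemma}\label{lem:isometry}
If $n\le m\le2n^3$ and $\eps$ is uniform on $\{-1,1\}^m$, then $\E W(\eps,-\eps)\lesssim\lambda^2m\rho^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Extend the sample to an infinite sequence, and let $P_m$ be the empirical distribution of its first $m$ terms. Let $e\in\{-1,1\}^{2m}$ equal $1$ in the first $m$ places and $-1$ in the others. Swapping observations $i$ and $m+i$ does not change the law of the sample. So, in the expectations of $W(e)$ and of $\norm u^2$ below, we may replace $e$ by $(\eps,-\eps)$ and condition on the data. Jensen's inequality and Lemma~\ref{lem:isometry} then give, for $n\le m\le2n^3$,
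\begin{equation}\label{eq:iso}
\E\sup_{h\in\F-\F}\bigl\{\norm h_P^2-3\norm h_{P_m}^2\bigr\}\le\frac{\E W(e)}m\lesssim\lambda^2\rho^2 .
\end{equation}

We first compare $\hat f_m$ with $\hat f_{2m}$ for $n\le m<n^3$. On the design $X_1,\dots,X_{2m}$, put
\[
\theta=(Y_1,\dots,Y_{2m}),\qquad v=\theta-\Pi(\theta),\qquad u=\Pi(\theta+ev)-\Pi(\theta).
\]
Let $u'$ be the vector of values of $\hat f_m-\hat f_{2m}$. Over $\C-\Pi(\theta)$, the vector $u'$ minimizes $\norm{v-\cdot}_{1+e}$ and $u$ minimizes $\norm{(1+e)v-\cdot}$. Adding the optimality conditions gives $\inner{(1+e)u'-u,u'-u}\le0$, and so $\norm{u'}_{1+e}^2\le3\norm u\norm{u'}$. Hence $\norm{u'}^2\le W(e)+6\norm u\norm{u'}$, which implies
\begin{equation}\label{eq:half}
\norm{u'}^2\le36\norm u^2+2W(e).
\end{equation}

To bound $u$, group coordinates $i$ and $m+i$ into one entry in $\HH=\R^2$. The $i$th entry of $(\eps,-\eps)v$ is $\eps_i(v_i,-v_{m+i})$, of length at most $3\sqrt2<5$. Apply \eqref{eq:scaling} with $\kappa=5/(\sigma\tau_m)\ge40$, where $\sigma=1/(8\lambda)$. The box $Q=[-5/4,5/4]^{2m}$ contains $\C$ and $\theta^{(\kappa)}$, and $Q^{+2\sigma}\subseteq[-3/2,3/2]^{2m}$. The replicated designs in \eqref{eq:delta} have between $2m$ and $4m$ points. Since $\lambda_m\lesssim\lambda$ and $m\rho^2\ge1$, Lemmas~\ref{lem:key} and~\ref{lem:transfer} yield
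\[
\E\norm u^2\lesssim\kappa^2\lambda^{11}m\rho^2\lesssim\lambda^{29}m\rho^2 .
\]
Together with \eqref{eq:half} and \eqref{eq:iso}, this shows that
\begin{equation}\label{eq:step}
\E\norm{\hat f_m-\hat f_{2m}}_P^2\lesssim\lambda^{29}\rho^2 .
\end{equation}

Next let $m=2^Jn$ with $n^3\le m<2n^3$, so that $J\le2\lambda$. Apply $g$ to $n$ observations drawn with replacement from the first $m$. Conditionally these form a sample from $P_m$, so $\E\norm{g-\hat f_m}_{P_m}^2\le\rho^2$. With probability at least $1-1/n$ the indices drawn are distinct. In that case $g$ receives a sample from $P$ that is independent of the other $m-n$ observations. Therefore
\[
\E\norm{g-f_P}_{P_m}^2\le\rho^2+4n/m+4/n\lesssim\rho^2 .
\]
It follows that $\E\norm{\hat f_m-f_P}_{P_m}^2\lesssim\rho^2$. Since $f_P$ is an almost sure limit of members of $\F$, \eqref{eq:iso} gives $\E\norm{\hat f_m-f_P}_P^2\lesssim\lambda^2\rho^2$.

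Adding the $J$ steps \eqref{eq:step} by Minkowski's inequality, we get $\LL_n^\iid\lesssim\lambda^{31}(\MM_n^\iid+1/n)$. Finally let $D=\sup\{|h(x)|:h\in\F-\F,\ x\in\X\}$. Then $\LL_n^\iid\le D^2$. The two-point method, with $X$ constant and $Y\in\{-2,2\}$, gives $\MM_n^\iid\gtrsim\min\{D^2,1/n\}$. So the term $1/n$ can be dropped.
\end{proof}

\section{Examples}\label{sec:examples}

Throughout this section $\sigma=1$.

\subsection{Pyramids}\label{sec:pyramids}

Long thin pyramids are standard examples on which least squares is suboptimal; see \citet{prasadan}. For a closed convex subset $D$ of the unit ball of $\R^n$, let
\[
\C(D)\coloneqq\{(t,\,n^{-1/4}ty):0\le t\le n^{1/4},\ y\in D\}\subseteq\R^{n+1}.
\]
We also regard $\C(D)$ as a class of functions on $\{0,1,\dots,n\}$.

\begin{proposition}[Pyramids]\label{prop:pyramids}
Let $n$ be large, and let $D$ be the unit ball or the cube $[-n^{-1/2},n^{-1/2}]^n$. For the design that uses each point once, $R(\C(D))\lesssim1$ and $M(\hat\theta,0)\gtrsim\sqrt n$. Moreover:
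\begin{enumerate}
\item[(a)] for the ball and this design, $\inf_g\sup_{\theta^*\in\R^{n+1}}M(g,\theta^*)\lesssim1$;
\item[(b)] for the cube, $\MM_{2(n+1)}(\C(D))\lesssim\sqrt n/\log n$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:pyramids}. By (a), least squares can be polynomially suboptimal at a particular design, even under misspecification. So the repetitions in Theorem~\ref{thm:fixed} are necessary. By (b), the factor in \eqref{eq:main} must grow at least as fast as $\log n$.

\subsection{Consequences for convex and Lipschitz regression}\label{sec:convex}

Let $\F_1$ be the class of $1$-Lipschitz functions from $[0,1]^d$ to $[-1,1]$, and let $\F_2$ consist of the convex members of $\F_1$. The well-specified minimax rate for $\F_s$, in average squared error, is $n^{-2s/(2s+d)}$; see \citep{kggs,wang}.

\begin{corollary}[Convex and Lipschitz regression]\label{cor:convex}
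Let $s\in\{1,2\}$ and $d>2s$. For large $n$, with constants depending on $d$,
\[
\frac{n^{-s/d}}{(\log n)^{27}}\lesssim\frac{\MM_n(\F_s)}n\lesssim n^{-s/d}
\qquad\text{and}\qquad
\frac{n^{-s/d}}{(\log n)^{29}}\lesssim\MM_n^\iid(\F_s)\lesssim n^{-s/d}.
\]
Least squares attains both upper bounds.
\end{corollary}

Estimating the best convex approximation to an arbitrary function is thus polynomially harder than estimating a convex function. In dimension $10$, for instance, the rates are $n^{-1/5}$ and $n^{-2/7}$, up to logarithms. The proof, in Appendix~\ref{app:convex}, requires no new priors. It is enough to find one design on which least squares is biased.

\section{Further discussion}\label{sec:discussion}

\subsection{A formula for the minimax risk}

Theorem~\ref{thm:fixed} reduces the minimax problem to the study of a single estimator, whose risk has a geometric description. Define
\[
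\Gamma_\C(\theta^*)\coloneqq\tfrac12\,\E\bigl[\norm{Y-\Pi(\theta^*)}^2-\norm{Y-\Pi(Y)}^2\bigr].
\]
This is half the expected gain in fit that least squares obtains by following the noise. For $\theta^*\in\C$ it is the localized Gaussian width $\E\max_{u\in\C-\theta^*}\{\sigma\inner{Z,u}-\norm u^2/2\}$. Let $\Lip(\Gamma_\C)$ be its Lipschitz constant on $\R^n$.

\begin{proposition}\label{prop:formula}
Let $G_n(\F)$ be the supremum of $R(\C_x)+\Lip(\Gamma_{\C_x})^2$ over designs with at most $n$ points. For every convex class,
\[
\lambda^{-28}G_n(\F)\lesssim\MM_{2n}(\F)\lesssim G_{2n}(\F).
\]
\end{proposition}

The price of misspecification is therefore the squared rate at which the local width varies. The two terms have appeared before in the analysis of least squares with $\theta^*\in\C$. \citet{kpr} bounded its variance by $R(\C)$. \citet{prasadan} related its optimality to a Lipschitz property of local widths, and \citet{wang} used the identity between the gradient of the gain and the bias. What is new is that the second term limits every estimator. The proof is in Appendix~\ref{app:formula}.

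\subsection{Logarithmic factors and particular designs}

We have not determined the best exponent of $\log n$ in \eqref{eq:main}. By Proposition~\ref{prop:pyramids} it lies between $1$ and $28$. Our lower bounds also use designs with uneven repetitions, so they do not give the minimax risk at a prescribed design such as a regular grid. Proposition~\ref{prop:pyramids}(a) shows that an answer at a prescribed design must involve more than the risk of least squares.

\appendix

\section{Proofs of lemmas in Section~\ref{sec:main}}

\subsection{Proof of the key lemma}\label{app:key}

Put $L\coloneqq4\lambda$. The first lemma says that an estimable map concentrates under a bounded product prior, and that its location depends only on the first $L$ moments of the prior. The Hermite calculation in its proof is standard \citep{cailow}.

\begin{lemma}[Exchanging priors]\label{lem:exchange}
Let $|S|\le n$, let $r\in\HH^S$ have $|r_i|\le1$, and let $T$ be a $1$-Lipschitz map from $[-1,1]^S$ to a Euclidean space. Suppose that the minimax squared error for estimating $T(t)$ from $tr+Z$ is at most $\delta^2$. Let $\nu,\nu'$ be laws on $[-1,1]$ with the same first $L$ moments. If $t\sim\nu^{\otimes S}$ and $t'\sim\nu'^{\otimes S}$, then
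\[
\bigl(\E\norm{T(t)-\E T(t)}^2\bigr)^{1/2}\le2\delta,
\qquad
\bigl(\E\norm{T(t')-\E T(t)}^2\bigr)^{1/2}\le4\delta+1 .
\]
\end{lemma}

\begin{proof}
The component of the $i$th observation orthogonal to $r_i$ is pure noise, so we may take $\HH=\R$. By increasing $\delta$ slightly, we may assume that some $g$ has risk at most $\delta^2$ everywhere.

Let $\varphi$ be the standard normal density. Then $\varphi(y-t_ir_i)\ge\varphi(|y|+1)$, and the right side has integral $p>1/4$. So the data can be generated as follows. Keep each index independently with probability $1-p$, obtaining a set $A$, and then apply a Markov kernel to $(A,t_A)$. Let $T=\sum_{I\subseteq S}T_I$ be the Hoeffding decomposition under $\nu^{\otimes S}$. Then
\[
\delta^2\ge\E\norm{T-\E[T\mid A,t_A]}^2=\sum_I\P(I\not\subseteq A)\,\E\norm{T_I}^2\ge p\,\E\norm{T-\E T}^2 .
\]
This is the first bound.

For the second, use the expansion $\varphi(y-a)=\varphi(y)\sum_\ell a^\ell H_\ell(y)/\ell!$, where $\int H_\ell H_{\ell'}\varphi=\ell!\,\one_{\{\ell=\ell'\}}$. By Cauchy--Schwarz, the total variation distance between $t_ir_i+Z_i$ and $t_i'r_i+Z_i$ is at most
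\[
\Bigl(\sum_{\ell>L}1/\ell!\Bigr)^{1/2}\le2^{-L/2}\le\frac1{4n^2}.
\]
We can therefore couple the two experiments so that their observations $y,y'$ differ with probability at most $1/(4n)$. Since
\[
\norm{T(t)-T(t')}\le\norm{T(t)-g(y)}+\norm{T(t')-g(y')}+2\sqrt n\,\one_{\{y\ne y'\}},
\]
the left side has $L^2$ norm at most $2\delta+1$. Now add the first bound.
\end{proof}

The second lemma replaces a measure by a sparse one, at the cost of a small correction on a wider interval.

\begin{lemma}[Matching moments]\label{lem:moments}
Let $K\ge8$, and let $\mu$ be a finite symmetric measure on $[-1/K,1/K]$ with $\int x^2\,d\mu=V$. Let $\mu'$ have mass $K^2V/2$ at each of $\pm1/K$, and the rest of the mass of $\mu$ at $0$. There is an even function $\psi$, supported on $[-1/4,1/4]$, such that $\mu$ and $\mu'+\psi\,dx$ have the same moments of orders $0,\dots,L$ and
\[
|\psi|\le c_0L^6V/K^2,
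\]
where $c_0\ge1$ is an absolute constant.
\end{lemma}

\begin{proof}
The mass of $\mu$ is at least $K^2V$, so $\mu'\ge0$. Let $P_\ell$ be the Legendre polynomials. The functions $\phi_\ell(x)=\sqrt{4\ell+2}\,P_\ell(4x)$ are orthonormal on $[-1/4,1/4]$ and bounded there by $\sqrt{4\ell+2}$. On that interval put
\[
\psi=\sum_{\ell\le L}b_\ell\phi_\ell,\qquad b_\ell=\int\phi_\ell\,d(\mu-\mu').
\]
Then $\psi$ is even and has the required moments. Bernstein's inequality for polynomials gives $|\phi_\ell^{(4)}|\lesssim\ell^{9/2}$ on $[-1/8,1/8]$. The measure $\mu-\mu'$ annihilates cubic polynomials, and $\int x^4\,d(\mu+\mu')\le2V/K^2$. Taylor's formula therefore gives $|b_\ell|\lesssim\ell^{9/2}V/K^2$. Summing over $\ell\le L$ proves the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By rescaling we may take $\sigma=1$. Put $\Delta^2=\delta^2(\C,1,Q^{+2})+1$. Let $K$ be the least positive integer with $K^2\ge2c_0\lambda L^6$, so that $K\ge8$ and $K^2\lesssim\lambda^7$. Set
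\[
\eta=\frac1{16\lambda^2},\qquad\beta=\frac\eta{2\lambda K^4},\qquad\tau^2=\lambda\beta=\frac1{32\lambda^2K^4}.
\]
Then $\tau\le1/K$ and $\tau^{-2}\lesssim\lambda^{16}$. If $n<K^4$, the left side of the lemma is at most $n\tau^2\le1$. Otherwise define $k\ge1$ by $K^{2k+2}\le n<K^{2k+4}$, and note that $k+1\le\lambda$.

For a random vector $u$ and a random set $A$, write
\[
[u]\coloneqq(\E\norm u^2)^{1/2},\qquad[u]_A\coloneqq\Bigl(\E\sum_{i\in A}|u_i|^2\Bigr)^{1/2}.
\]

\medskip\noindent\emph{Step 1: a sequence of priors and designs.}
Fix $\tau'\in\{0,\tau\}$. We give each index $i$ a weight $w_i$ and a real \emph{mark} $\xi_i$, and update them in stages. The histories of different indices will be independent and identically distributed.

Initially, place each index in one of the disjoint sets $B_0,\dots,B_k,A_0$, with $\P(i\in B_j)=\beta K^{-2j}$. Then $\alpha_0\coloneqq\P(i\in A_0)\ge1/2$. Let the $U_i$ be independent and uniform on $[-1/2,1/2]$, and set
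\begin{equation}\label{eq:initial}
(w_i,\xi_i)=
\begin{cases}
(1,\ \tau'\eps_i),&i\in A_0,\\
(K^{2j},\ \tau'\eps_i+K^jU_i),&i\in B_j.
\end{cases}
\end{equation}
The marks on $B_j$ are held in reserve to absorb the correction $\psi$ at stage $j$. Put $\alpha_j=\eta K^{-2j}$ for $j\ge1$, and $p_j=\alpha_j+\beta K^{-2j}$ for $j\ge0$.

At the start of stage $j\in\{0,\dots,k\}$ there will be a set $A_j$, disjoint from $B_j,\dots,B_k$, with the following properties.
\begin{itemize}
\item $\P(i\in A_j)=\alpha_j$, and $w_i=K^{2j}$ on $A_j$.
\item Given $i\in A_j$, the mark $\xi_i$ is symmetric and $|\xi_i|\le K^{j-1}$.
\item $V_j\coloneqq\E\,\xi_i^2\one_{\{i\in A_j\}}\le(\lambda+j)\beta$.
\item Indices in $B_j,\dots,B_k$ have their initial weights and marks. All other indices outside $A_j$ have mark $0$.
\end{itemize}
These hold for $j=0$. Put $S_j=A_j\cup B_j$. Then $\P(i\in S_j)=p_j$, the weight is $K^{2j}$ throughout $S_j$, and
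\begin{equation}\label{eq:second}
\E\,\xi_i^2\one_{\{i\in S_j\}}\le V_j+\beta\le2\lambda\beta .
\end{equation}

We now describe stage $j<k$. Consider the measures
\[
\mu=K^{2j}\,\P(\xi_i/K^j\in\cdot\,,\ i\in A_j),\qquad
\chi=K^{2j}\,\P(\xi_i/K^j\in\cdot\,,\ i\in B_j).
\]
The first satisfies the assumptions of Lemma~\ref{lem:moments} with $V=V_j$. The second is symmetric, is supported on $[-1,1]$, has mass $\beta$, and has density $\beta$ on $[-1/4,1/4]$. By the choice of $K$, the correction in Lemma~\ref{lem:moments} satisfies $|\psi|\le\beta$. Hence
\[
\nu_j=\frac{\mu+\chi}{K^{2j}p_j}
\qquad\text{and}\qquad
\nu_j'=\frac{\mu'+\chi+\psi\,dx}{K^{2j}p_j}
\]
are symmetric probability laws on $[-1,1]$ with the same first $L$ moments. Here $\nu_j$ is the law of $\xi_i/K^j$ given $i\in S_j$. Since $\int\psi=0$,
\begin{equation}\label{eq:sparse}
p_j\,\nu_j'(\R\setminus\{0\})\le K^{-2j}(K^2V_j+\beta)\le2\lambda\beta K^{2-2j}=\alpha_{j+1}\le p_j .
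\end{equation}
Stage $j$ consists of two moves.
\begin{enumerate}
\item[(i)] \emph{Exchange.} For each $i\in S_j$, redraw $\xi_i/K^j$ independently from $\nu_j'$.
\item[(ii)] \emph{Replicate.} Put in $A_{j+1}$ every $i\in S_j$ whose new mark is nonzero. Add each remaining $i\in S_j$ independently, with the probability that makes $\P(i\in A_{j+1})=\alpha_{j+1}$. This is possible by \eqref{eq:sparse}. Raise the weights on $A_{j+1}$ to $K^{2j+2}$.
\end{enumerate}
The exchange preserves second moments, so $V_{j+1}\le V_j+\beta$. The other three properties also hold at stage $j+1$.

Weights never decrease, and the final weights $\bar w$ satisfy
\begin{equation}\label{eq:budget}
\E(\bar w_i-1)\le\sum_{j=1}^kp_jK^{2j}\le2\lambda\eta\le\tfrac14,
\qquad \bar w_i\le K^{2k}\le n/K^2 .
\end{equation}
Chernoff's bound for the independent variables $K^2(\bar w_i-1)/n\in[0,1]$ gives
\[
\P\Bigl(\sum_i\bar w_i>2n\Bigr)\le\exp\bigl((e-1)K^2/4-K^2\bigr)\le\frac1{2n}.
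\]
For every $w$, the estimator $\Pi_w(Y)$ shows that $\delta_w^2\le2n$. Consequently, with $\Theta=Q^{+2}$ in \eqref{eq:delta}, the weights at every stage satisfy
\begin{equation}\label{eq:Edelta}
\E\delta_w^2\le\Delta^2 .
\end{equation}

\medskip\noindent\emph{Step 2: the effect of an exchange.}
Fix $\theta'\in Q^{+1}$, and put $f=\Pi(\theta')$ and $v=\theta'-f$. With the notation \eqref{eq:u}, let $u_j$ be the value of $u(v+\xi r,w)$ at the start of stage $j$. Let $u_j'$ be its value just after the exchange. Steps 2 and 3 will show that
\begin{equation}\label{eq:claim}
[u_0]\le6\lambda^2K\Delta .
\end{equation}

Let $\G_j$ be the $\sigma$-field generated by $S_j$, the weights $w$ at the start of stage $j$, and the marks outside $S_j$ at that time. The weight is constant on $S_j$, and different indices are independent. So, given $\G_j$, the normalized marks $t_i=\xi_i/K^j$ for $i\in S_j$ are independent. Their law is $\nu_j$ before the exchange and $\nu_j'$ after it.

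Condition on $\G_j$, and consider the model \eqref{eq:weighted} with mean
\[
f+(v+\xi r)/w=(1-1/w)f+\theta'/w+\xi r/w .
\]
This mean lies in $Q^{+2}$ for every $t\in[-1,1]^{S_j}$, because $|\xi_i|\le\sqrt{w_i}$. Its projection is $f+T(t)$, where $T(t)=u(v+\xi r,w)$. By \eqref{eq:nonexp}, $T$ is $1$-Lipschitz into the norm $\norm\cdot_w$. The observations outside $S_j$ have a known law, and for $i\in S_j$,
\[
\sqrt{w_i}\,(Y_i-f_i-v_i/w_i)=t_ir_i+Z_i .
\]
Thus Lemma~\ref{lem:exchange} applies with $\delta=\delta_w$. Put $\bar u_j=\E[u_j\mid\G_j]$. Using \eqref{eq:Edelta} and $\Delta\ge1$, we get
\begin{equation}\label{eq:conc}
\E\norm{u_j-\bar u_j}_w^2\le(2\Delta)^2,\qquad\E\norm{u_j'-\bar u_j}_w^2\le(5\Delta)^2 .
\end{equation}
The first bound holds for $j\le k$ and the second for $j<k$. Since $w\ge1$, it follows that
\begin{equation}\label{eq:exchange}
[u_j'-u_j]\le7\Delta .
\end{equation}

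\medskip\noindent\emph{Step 3: the effect of replication.}
Let $a_j=p_j^{-1/2}[\bar u_j]_{S_j}$, and note that $a_0\le2[u_0]$. Given $\G_j$, an index in $S_j$ belongs to $A_j$ with probability $\alpha_j/p_j$, and to $A_{j+1}$ with probability $\alpha_{j+1}/p_j$. Since $\bar u_j$ is $\G_j$-measurable,
\begin{equation}\label{eq:thin}
[\bar u_j]_{A_j}=\sqrt{\alpha_j}\,a_j,\qquad[\bar u_j]_{A_{j+1}}=\sqrt{\alpha_{j+1}}\,a_j .
\end{equation}
Recall that $K^{j+1}\sqrt{\alpha_{j+1}}=\sqrt\eta$, and that the weight on $A_{j+1}$ before replication is $K^{2j}$. So \eqref{eq:conc} and \eqref{eq:thin} give
\[
K^{j+1}[u_j']_{A_{j+1}}\le\sqrt\eta\,a_j+5K\Delta .
\]
The added weight vanishes outside $A_{j+1}$, and on $A_{j+1}$ it is a constant smaller than $K^{2j+2}$. By \eqref{eq:reweight},
\begin{equation}\label{eq:replicate}
K^{j+1}[u_{j+1}]_{A_{j+1}}\le\sqrt\eta\,a_j+5K\Delta,
\qquad
[u_{j+1}-u_j']\le\tfrac12\bigl(\sqrt\eta\,a_j+5K\Delta\bigr).
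\end{equation}
Now apply \eqref{eq:thin} and \eqref{eq:conc} at stage $j+1$:
\[
\sqrt\eta\,a_{j+1}=K^{j+1}[\bar u_{j+1}]_{A_{j+1}}\le K^{j+1}[u_{j+1}]_{A_{j+1}}+2\Delta\le\sqrt\eta\,a_j+6K\Delta .
\]
By induction $\sqrt\eta\,a_j\le2\sqrt\eta\,[u_0]+6jK\Delta$. The second bound in \eqref{eq:replicate} becomes
\begin{equation}\label{eq:repl2}
[u_{j+1}-u_j']\le\sqrt\eta\,[u_0]+3\lambda K\Delta .
\end{equation}

At the start of stage $k$ the marks vanish outside $S_k$. The optimality condition for $f=\Pi(\theta')$ shows that $u(v,w)=0$ for every $w$. Hence, by \eqref{eq:nonexp} and \eqref{eq:second},
\[
[u_k]^2\le2\lambda\beta\,nK^{-2k}\le2\lambda\beta K^4\le1 .
\]
Summing \eqref{eq:exchange} and \eqref{eq:repl2} over $j<k$ gives
\[
[u_0]\le1+7\lambda\Delta+3\lambda^2K\Delta+\lambda\sqrt\eta\,[u_0].
\]
Since $\lambda\sqrt\eta=1/4$ and $K\ge8$, this proves \eqref{eq:claim}.

\medskip\noindent\emph{Step 4: removing the reserve marks.}
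Take the initial weights and marks \eqref{eq:initial} with $\tau'=\tau$, and put $b=\theta+\xi r$. Define
\[
f^0=\Pi(\theta),\qquad f^1=\Pi(\theta+\tau\eps r),\qquad
y^\ell=\Pi_w\bigl(f^\ell+(b-f^\ell)/w\bigr)\quad(\ell=0,1).
\]
Inequality \eqref{eq:claim} with $\theta'=\theta$ and $\tau'=\tau$ gives $[y^0-f^0]\le6\lambda^2K\Delta$. Conditionally on $\eps$, we may also apply it with $\theta'=\theta+\tau\eps r$ and $\tau'=0$. This gives the same bound for $[y^1-f^1]$.

The arguments of $\Pi_w$ in $y^1$ and $y^0$ differ by $(1-1/w)(f^1-f^0)$. The initial weights are independent of $\eps$, so \eqref{eq:budget} yields
\[
[y^1-y^0]^2\le\E\sum_i(w_i-1)|f_i^1-f_i^0|^2\le\tfrac14[f^1-f^0]^2 .
\]
By the triangle inequality, $[f^1-f^0]\le24\lambda^2K\Delta$. Squaring and using $K^2\lesssim\lambda^7$ completes the proof.
\end{proof}

\subsection{Proofs of the random design lemmas}\label{app:random}

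\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Let $P$ be the law of $(x_I,Y')$, where $I$ is uniform on $\{1,\dots,m\}$ and $Y'\in\{-2,2\}$ has conditional mean $\theta_I^*$. The vector of values of $f_P$ on the design is $\Pi(\theta^*)$. We simulate an approximate sample of size $n$ from $P$.

Put $t=4\lambda$. By sufficiency, from $Y_i$ we can generate $t$ independent $N(\theta_i^*,t\sigma^2)$ variables, where $t\sigma^2=1/(16\lambda)$. Draw $n$ independent uniform indices. Since $n\le m$, the probability that some index is drawn more than $t$ times is at most $m/t!\le1/n$. Outside this event, give each draw an unused Gaussian variable belonging to its index. Truncate that variable to $[-2,2]$, and draw a response in $\{-2,2\}$ with the truncated value as its mean.

As $|\theta_i^*|\le3/2$, truncation changes the mean by at most $e^{-2\lambda}\le n^{-2}$. The simulated sample is therefore within $2/n$ of $P^{\otimes n}$ in total variation. Apply $g$ to it and evaluate the result on the design. Since $\norm{g-f_P}_P^2\le4$, the risk is at most $m(\rho^2+8/n)\le9m\rho^2$.
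\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:isometry}]
We compare norms by means of sup-norm covers, as in \citet{srebro}. Recall that $\F$ \emph{$\gamma$-shatters} $z_1,\dots,z_D$ if there are levels $c_i$ such that, for each $b\in\{-1,1\}^D$, some $f_b\in\F$ has $b_i(f_b(z_i)-c_i)\ge\gamma$ for all $i$. By taking convex combinations one coordinate at a time, we may arrange that $f_b(z_i)=c_i+b_i\gamma$.

Let $X$ be uniform on such a set, and let $Y\in\{-2,2\}$ have conditional mean $f_b(X)$. For $n$ observations, patterns that differ in one coordinate have Kullback--Leibler divergence $\lesssim n\gamma^2/D$. If $D\ge n\gamma^2$, Assouad's lemma \citep{tsybakov} gives $\MM_n^\iid\gtrsim\gamma^2$. So if $\gamma$ is a large enough absolute multiple of $\rho$, every $\gamma$-shattered set has fewer than $n\gamma^2$ points. We may assume $\gamma\le1$, since $W\le4m$.

We use the following bound of \citet{alon}. If a $[-1,1]$-valued class $\gamma$-shatters no more than $D\ge1$ points, then on any $N$ points it has a sup-norm cover of radius $4\gamma$ and log-cardinality $\lesssim D\log^2(2N/\gamma)$. It follows that $\C-\C$ has a sup-norm cover $\mathcal N\subseteq[-2,2]^{2m}$ of radius $8\gamma$ with $\log|\mathcal N|\lesssim\lambda^2n\rho^2$.

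If $|a-\tilde a|\le8\gamma$, then $a^2\le\frac43\tilde a^2+4(8\gamma)^2$ and $3a^2\ge2\tilde a^2-6(8\gamma)^2$. Hence
\[
W(e)\le10m(8\gamma)^2+\tfrac13\max_{h\in\mathcal N}\Bigl\{-5\sum_ie_ih_i^2-\norm h^2\Bigr\}.
\]
For $e=(\eps,-\eps)$, the sum $\sum_ie_ih_i^2$ is sub-Gaussian with variance proxy at most $\sum_ih_i^4\le4\norm h^2$. So the expression in braces, divided by $50$, has exponential moment at most $1$. Its expected maximum is at most $50\log|\mathcal N|$, and the lemma follows.
\end{proof}

\section{Proofs for Section~\ref{sec:examples}}

\subsection{Proof of Proposition~\ref{prop:pyramids}}\label{app:pyramids}

Put $h=n^{1/4}$. The estimator $(Y_0,0)$ shows that $R(\C(D))\le2$.

Let $w_i\ge0$ be the multiplicity of the point $i$. For the ball take $w\equiv1$, and for the cube allow any $w$ with $\sum_iw_i\le4n$. In both cases $\norm y_w^2\le4$ on $D$. The projection depends only on the averages $\theta_i$ of the means over copies, so we work in the model \eqref{eq:weighted}. If $w_0=0$, the zero estimator has risk at most $4$. Suppose then that $w_0\ge1$, and let
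\[
N(\theta)=\max_{y\in D}\sum_{i\ge1}w_i\theta_iy_i .
\]
The maximum of $\inner{\theta,z}_w-\norm z_w^2/2$ over the points $z\in\C(D)$ with $z_0=t$ lies between $q(t)-2$ and $q(t)$, where
\[
q(t)=(w_0\theta_0+N(\theta)/h)\,t-w_0t^2/2 .
\]
The maximizer $t(\theta)$ of $q$ on $[0,h]$ is the truncation of $\theta_0+N(\theta)/(w_0h)$. By strong concavity,
\[
\norm{\Pi_w(\theta)-(t(\theta),0)}_w^2\le8 .
\]
For $w\equiv1$, the event $\{Z_0\ge0,\ N(Z)\ge\sqrt n/2\}$ has probability bounded below, and $t(Z)\ge h/2$ on it. Thus $M(\hat\theta,0)\gtrsim\sqrt n$.

Substituting $Y_0$ and an estimator $\hat N$ into the formula for $t(\theta)$ gives an estimator with misspecified risk
\begin{equation}\label{eq:pyr}
\lesssim1+n^{-1/2}\,\E(\hat N-N(\theta))^2 .
\end{equation}
For the ball, $N(\theta)$ is a Euclidean norm. The statistic $U=\sum_{i\ge1}(Y_i^2-1)$ has mean $N^2$ and variance $2n+4N^2$. For $\hat N=\sqrt{U_+}$ we have $(\hat N-N)^2\le\min\{|U-N^2|,(U-N^2)^2/N^2\}$. Hence $\E(\hat N-N)^2\lesssim\sqrt n$, which proves (a).

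For the cube, $N(\theta)=n^{-1/2}\sum_{i\ge1}w_i|\theta_i|$. We use the logarithmic bias reduction for absolute values \citep{lepski,cailow}, in Fourier form. Let $\omega$ be smooth, even and supported on $[-1,1]$, with $\omega(0)=1$, and put $a^2=\frac12\log n$. Let $k$ be the Schwartz function with Fourier transform $\hat k(t)=\omega(t/a)e^{t^2/2}$, and let $\Psi=|\cdot|*k$. The function $k*\varphi$ has Fourier transform $\omega(t/a)$, so $|\E\Psi(x+Z_1)-|x||\lesssim1/a$ for all $x$. By the Gaussian Poincar\'e inequality,
\[
\operatorname{Var}\Psi(x+Z_1)\le\norm k_{L^1}^2\lesssim\norm{\hat k}_{L^2}^2+\norm{\hat k'}_{L^2}^2\lesssim a^3\sqrt n .
\]
Take $\hat N=n^{-1/2}\sum_{i\ge1}\sqrt{w_i}\,\Psi(\sqrt{w_i}\,Y_i)$. Since $\sum_i\sqrt{w_i}\le\sum_iw_i\le4n$, its mean squared error is $\lesssim n/a^2+a^3\sqrt n\lesssim n/\log n$. Now (b) follows from \eqref{eq:pyr}. \qed

\subsection{Proof of Corollary~\ref{cor:convex}}\label{app:convex}

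Constants in this proof may depend on $d$. The sup-norm entropy of $\F_s$ at radius $\gamma$ is $\lesssim\gamma^{-d/s}$ \citep{kolmogorov,bronshtein}. Since $d>2s$, Dudley's bound gives
\begin{equation}\label{eq:dudley}
\Bigl(\E\sup_{f\in\F_s}\Bigl|\sum_{i\le m}\zeta_if(x_i)\Bigr|^2\Bigr)^{1/2}\lesssim m^{1-s/d}
\end{equation}
for any $m$ points and any independent centered $1$-sub-Gaussian $\zeta_i$. The fixed design upper bound follows from $\norm{\hat\theta-\Pi(\theta^*)}^2\le\inner{Z,\hat\theta-\Pi(\theta^*)}$. In random design, $\norm{\hat f_n-f_P}_P^2$ is at most the excess risk. Its expectation is $\lesssim n^{-s/d}$ by symmetrization, contraction and \eqref{eq:dudley}.

For the lower bounds we adapt the piecewise affine functions of \citet{kggs} and the triangular waves used by \citet{wang}. Our designs consist of $N$ \emph{noisy} points, where $r_i=1$, and $O(N)$ \emph{anchors}, where $r_i=0$. We identify functions with their vectors of values, and set
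\[
\Gamma(y)=\E\max_{z\in\C}\bigl\{\inner{\eps r,z-y}-\tfrac12\norm{z-y}^2\bigr\}
=\tfrac12N-\tfrac12\E\dist^2(y+\eps r,\C).
\]
Its gradient is $\E\Pi(y+\eps r)-y$. We will find $q_0,q_1\in\F_s$ with
\begin{equation}\label{eq:goal}
\Gamma(q_1)-\Gamma(q_0)\gtrsim N^{1-s/d},\qquad\norm{q_1-q_0}^2\lesssim N^{1-s/d},
\end{equation}
for a sequence of sizes $N\to\infty$ with bounded consecutive ratios. By the mean value theorem, some $y\in\C$ then has
\[
\E\norm{\Pi(y+\eps r)-y}^2\gtrsim N^{1-s/d}.
\]
Choosing $N\asymp n$ with at most $n/2$ design points, we get the lower bound on $\MM_n$ from \eqref{eq:fixed} and \eqref{eq:deltaM}. Choosing $N\asymp n$ with at least $n$ design points, we apply \eqref{eq:scaling} with $\kappa=8\lambda/\tau$, and then Lemmas~\ref{lem:key} and~\ref{lem:transfer}. This gives $n^{1-s/d}\lesssim\lambda^{29}(n\MM_n^\iid+1)$, which is the other lower bound. It remains to prove \eqref{eq:goal}.

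\medskip\noindent\emph{The convex case.}
Let $A,J$ be positive integers, and divide $[0,1]^d$ into $J^d$ equal cubic cells. In each cell, divide the concentric cube of half the side into $m=(2AJ)^d$ equal subcubes, and take their centers as noisy points. Each cell also contributes $m$ anchors at its center and $m$ at each of its vertices. Then $N=(2AJ^2)^d$, and distinct design points are at least $h=N^{-1/d}/2$ apart.

Let $q_1(x)=|x|^2/(4d)$, with tangent plane $T_i$ at $x_i$, and let $b=h^2/(8d)$. The function $\max_i(T_i+b\eps_ir_i)$ belongs to $\F_2$ and equals $q_1(x_i)+b\eps_ir_i$ at $x_i$. Hence $\Gamma(q_1)\ge N(b-b^2/2)\gtrsim N^{1-2/d}$, with a constant independent of $A$.

Let $q_0$ be the maximum of the tangent planes at the cell centers. It is affine on each cell, and $\norm{q_1-q_0}^2\lesssim NJ^{-4}=4A^2N^{1-2/d}$. For $f\in\F_2$, the function $u=f-q_0$ is convex on each cell. Let $a$ be the maximum of $|u|$ over the anchors of a given cell. Convexity gives $u\le a$ on the cell, and reflection through the center gives $u\ge-3a$. So $u$ is $24aJ$-Lipschitz on the inner cube. After that cube is rescaled to $[0,1]^d$, the function $u$ belongs to $12a\F_2$.

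By \eqref{eq:dudley}, the cell therefore contributes at most $a\zeta-ma^2/2\le\zeta^2/(2m)$ to the maximum defining $\Gamma(q_0)$, where $\zeta$ does not depend on $f$ and $\E\zeta^2\lesssim m^{2-4/d}$. Summing over cells,
\[
\Gamma(q_0)\lesssim Nm^{-4/d}=(2A)^{-2}N^{1-2/d}.
\]
Fixing $A$ large and letting $J$ vary proves \eqref{eq:goal}.

\medskip\noindent\emph{The Lipschitz case.}
Let $m=AJ$ and $h=1/(mJ)$. Divide $[0,1]^d$ into $N=h^{-d}$ cubes of side $h$, and take their centers as noisy points. Cut each grid line in the first coordinate direction into $J$ segments of $m$ points. Put $m$ anchors at the first point of every segment and $m$ at the last. The values $\eps_ih/2$ on the grid extend to a member of $\F_1$. So $q_1=0$ satisfies $\Gamma(q_1)\ge Nh/2-3Nh^2/8\ge Nh/8$.

Let $q_0(x)$ be the distance from the first coordinate of $x$ to $(2/J)\mathbb Z$. Then $\norm{q_0}^2\le3N/J^2=3ANh$. For $f\in\F_1$, the function $u=f-q_0$ is monotone on each segment. If its variation there is $V$, the anchors of that segment contribute at least $mV^2/4$ to $\norm u^2/2$.

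Let $b$ divide $A$, and split each segment into blocks of $b$ consecutive points. In $\inner{\eps r,u}$, replace $u$ on each block by its value at the first point of the block. The error is at most $bV$ per segment, and $bV-mV^2/4\le b^2/m$. Applying \eqref{eq:dudley} to the $N/b$ block sums of signs gives
\[
\Gamma(q_0)\lesssim\sqrt b\,(N/b)^{1-1/d}+b^2N/m^2=\bigl(b^{1/d-1/2}+b^2/A\bigr)Nh .
\]
Fix $b$ large and then $A$ large. Since $Nh=N^{1-1/d}$, this proves \eqref{eq:goal}. \qed

\section{Proof of Proposition~\ref{prop:formula}}\label{app:formula}

By Theorem~\ref{thm:fixed}, it suffices to show that every closed convex $\C\subseteq\R^n$ satisfies
\[
\max\{R(\C),\Lip(\Gamma_\C)^2\}\le\sup_{\theta^*}M(\hat\theta,\theta^*)\le16R(\C)+\Lip(\Gamma_\C)^2 .
\]
We have $2\Gamma_\C(\theta)=n\sigma^2+\dist^2(\theta,\C)-\E\dist^2(\theta+\sigma Z,\C)$. Hence $\nabla\Gamma_\C(\theta)=\E\Pi(\theta+\sigma Z)-\Pi(\theta)$, and $\Lip(\Gamma_\C)$ is the supremum of the norm of the bias. This gives the lower bound. For the upper bound, we show that $X=\Pi(\theta^*+\sigma Z)$ has variance $V\coloneqq\E\norm{X-\E X}^2\le16R(\C)$.

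The transportation inequality of \citet{talagrand} states that $W_2^2(\nu,\pi)\le2\sigma^2\operatorname{KL}(\nu\,\|\,\pi)$ for all $\nu$, when $\pi=N(\theta^*,\sigma^2I_n)$. It is preserved by $1$-Lipschitz maps, so it also holds when $\pi$ is the law of $X$. Let $\nu$ be the posterior law of $X$ given $X+2\sigma Z'$, where $Z'$ is an independent standard Gaussian vector. The mutual information $\E\operatorname{KL}(\nu\,\|\,\pi)$ is at most $V/(8\sigma^2)$, so $\E W_2^2(\nu,\pi)\le V/4$.

The square root of the variance is $1$-Lipschitz in $W_2$. By Minkowski's inequality, the expected posterior variance is at least $(\sqrt V-\sqrt V/2)^2=V/4$. Now fix $z\in\C$. The law of $(X+z)/2$ is a prior on $\C$, and its Bayes risk at noise level $\sigma$ is at least $V/16$. Thus $V\le16R(\C)$. \qed

\end{document}
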